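\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{{\em Proof\/}. }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{An Existence Criterion for Solitons in\\ Almost Periodic One-Dimensional Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary nonlinear Schr\"odinger equation on the line with almost periodic coefficients, without assuming a spectral gap. We prove that a nonzero solution vanishing at infinity exists if and only if the trivial solution is unstable. In particular, if the Lyapunov exponent is positive, then every equation of the envelope has such a solution. It has finite energy under a Diophantine condition, and decays exponentially if, in addition, the potential is analytic with two frequencies. The proof regards the nonlinearity as a control of the Pr\"ufer angle and adapts Mather's construction of connecting orbits. As applications, we obtain decaying waves at all frequencies in generic quasi-periodic Kerr media, and exponentially localized waves at all frequencies outside a discrete set in random media.
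\end{abstract}

\section{Introduction}

This paper is about the stationary nonlinear Schr\"odinger equation
$$
-u''+V(x)u=\pm f(x,u),\qquad x\in\R,
$$
with coefficients that are almost periodic in $x$. The frequency of the standing wave is included in $V$. Our aim is to decide exactly when there is a nonzero solution that vanishes at infinity, that is, a soliton or homoclinic.

Serra, Tarallo and Terracini \cite{stt} found such solutions when the linear part is positive definite (see also \cite{cmn}). Pankov \cite{pa} proved that they exist whenever zero lies in a spectral gap. For periodic coefficients, gaps are nearly the whole story. Solitons may survive at a band edge \cite{bd}, but inside a band the trivial solution of the cubic equation is stable \cite{or}, which excludes them.

Almost periodic media are different. The Lyapunov exponent may be positive on the spectrum \cite{fsw,ss}, so that linear waves do not propagate although there is no gap. Then the linear part is not invertible, there is no exponential dichotomy, and the usual linking geometry of the energy is lost. Solitons with frequency in a localized spectrum have been studied for random lattice equations. There, small divisor methods give families parameterized by Cantor sets \cite{afs,af,lw}; see \cite{ka} for the physical picture.

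\vspace{1ex}

We show that the only obstruction to existence is stability. Apart from a necessary sign condition in the defocusing case, \emph{a soliton exists if and only if the trivial solution is unstable}. No arithmetic condition, smoothness in $x$ or smallness is required, and no frequencies or phases are excluded. A positive Lyapunov exponent always produces instability. In that case we also estimate the decay of the soliton, for every phase.

The proof does not use the energy functional. We view $W=f(x,u)/u$ as a control that turns the Pr\"ufer angle of the linear equation, at a cost given by a Legendre transform of the nonlinearity. Optimal controls generate solutions. This leads to a degenerate twist system on a half-cylinder, whatever the spectrum is. For periodic twist systems, Mather \cite{ma} constructed orbits that cross Birkhoff's regions of instability. Bernard \cite{be} recast the construction in terms of the Lax--Oleinik operator, whose argument is modified at places which optimal orbits avoid. We borrow this idea.

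Three further points have to be settled. First, the system is only recurrent in $x$. Second, infinitely many modifications are needed to reach the origin, and the resulting solution must be kept from being zero. Third, decay estimates require a quantitative version of each step. That version uses only a few hyperbolic stretches of the medium, and is insensitive to the resonances between them.

Our nonlinearities are odd, which is not assumed in \cite{pa}. The method is one-dimensional, and it does not settle the existence of gap solitons in general almost periodic media of higher dimension.

\vspace{1ex}

In optical terms, \cite{pa} gives solitons of an almost periodic photonic crystal at the frequencies in its gaps. We obtain them at every frequency with a finite localization length. For a generic quasi-periodic Kerr coefficient we obtain decaying waves at all frequencies. The method also applies to random media, where it needs no Cantor set of frequencies.

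\vspace{1ex}

Section~\ref{s2} fixes notation and Section~\ref{s3} states the main results. The control problem is introduced in Section~\ref{s4}. Section~\ref{s5} studies its invariant foliations, and Section~\ref{s6} constructs solutions in their absence. The main results are proved in Section~\ref{s7}, and Section~\ref{s8} contains the applications.

\section{Preliminaries}\label{s2}

We denote by $BS(\R)$ the space of real functions with finite Stepanov norm $\|V\|_{BS}=\sup_t\int_t^{t+1}|V|\,dx$. For $V\in BS(\R)$, the operator $L=-d^2/dx^2+V$ is self-adjoint in $L^2(\R)$, bounded below and unbounded above. Its form domain is $H^1(\R)$, and its spectrum is denoted by $\sigma(L)$.

We identify an equation with the pair $(V,f)$, and $T_y$ denotes the shift $x\mapsto x+y$ of the coefficients. We say that $(V_n,f_n)\to(V,f)$ \emph{locally} if, for every $R$,
$$
|V_n-V|+\sup_{|u|\le R}|f_n(\cdot,u)-f(\cdot,u)|\to0
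$$
in $L^1_{\rm loc}(\R)$. We say that it converges \emph{uniformly} if the same holds in $BS(\R)$.

An equation is \emph{almost periodic} if every sequence of its shifts has a uniformly convergent subsequence. The limits form its \emph{envelope}. If the shifts $T_{y_k}$ of an equation converge uniformly, then the shifts $T_{-y_k}$ of the limit converge to the original equation. The set $\sigma(L)$ is the same throughout the envelope (see \cite{lz} and \cite[Section~2]{pa}).

An equation is \emph{recurrent} if $T_{y_k}(V,f)\to(V,f)$ locally along some sequence $y_k\to+\infty$, and also along some sequence $y_k\to-\infty$. Such sequences are called \emph{returning}. Almost periodic equations are recurrent. The \emph{reflected} equation has the coefficients $V(-x)$ and $f(-x,u)$.

\vspace{1ex}

For a function $u$ we write $z=(u,u')$. Let $A(y,x)\in SL_2(\R)$ be the transfer matrix of $Lu=0$ from $x$ to $y$. For almost periodic $V$, the \emph{Lyapunov exponent} is
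\begin{equation}\label{gam}
\gamma=\lim_{\ell\to\infty}\frac1\ell\sup_x\log\|A(x+\ell,x)\|=\inf_{\ell>0}\frac1\ell\sup_x\log\|A(x+\ell,x)\|.
\end{equation}
The equality is due to subadditivity. By \cite{fu}, $\gamma$ coincides with the usual almost sure exponent on the envelope. For every $\kappa>0$,
\begin{equation}\label{upper}
\|A(y,x)\|\le C_\kappa e^{(\gamma+\kappa)|y-x|}.
\end{equation}

Finally, let $u''=Yu$ on an interval $D$ of length $1$, with $\int_D|Y|\le M$. Then $\max_D|u'|\le(M+2)\max_D|u|$. Hence $|u|\ge\frac12\max_D|u|$ on a subinterval of length $1/(2M+4)$, and for $p\ge1$
\begin{equation}\label{elem}
\max_D|z|^p\le C(M,p)\int_D|u|^p\,dx.
\end{equation}

\section{Statement of Problem and Main Results}\label{s3}

Let $\chi=\pm1$. We consider the equation
\begin{equation}\label{E}
-u''+V(x)u=\chi f(x,u).
\end{equation}
Solutions have locally absolutely continuous derivatives. Put $F(x,u)=\int_0^uf(x,s)\,ds$, $g(x,u)=f(x,u)/u$ and $g(x,0)=0$. The following assumptions are in force throughout, with conditions in $x$ understood almost everywhere.

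\begin{description}
\item[$(i)$] {\em $V\in BS(\R)$, and $\sigma(\chi L)$ meets $(0,\infty)$.}
\item[$(ii)$] {\em The function $f$ is measurable in $x$ and odd in $u$. It is Lipschitz continuous in $u$ on bounded sets, uniformly in $x$. Furthermore, $g(x,u)\to\infty$ as $u\to\infty$, uniformly in $x$, and $\inf_x[g(x,v)-g(x,u)]>0$ whenever $0<u<v$.}
\item[$(iii)$] {\em There are $p>2$ and $c_1,c_2>0$ such that $c_1|u|^{p-2}\le g(x,u)\le c_2|u|^{p-2}$ for $|u|\le1$.}
\end{description}

These assumptions pass to the envelope. With other constants, $(iii)$ holds on every bounded set of $u$. We put $q=p/(p-2)>1$.

\vspace{1ex}

{\bf Example.} Any finite sum of terms $Q_j(x)|u|^{p_j-2}u$, with $p_j>2$ and with each $Q_j$ lying between two positive constants, satisfies $(ii)$ and $(iii)$.

\vspace{1ex}

A solution \emph{vanishes at infinity} if it is defined on $\R$ and $u(x)\to0$ as $|x|\to\infty$. By (\ref{elem}), $u'(x)\to0$ as well. The trivial solution is \emph{stable} if for every $\kappa>0$ there is $\delta>0$ with the following property: a solution with $|z(x_0)|<\delta$ at some point $x_0$ extends to $\R$ and satisfies $|z|\le\kappa$ everywhere. Otherwise it is \emph{unstable}.

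\begin{theorem}\label{t1}
Let equation (\ref{E}) be almost periodic. The following statements are equivalent.

$(a)$ Equation (\ref{E}) has a nonzero solution that vanishes at infinity.

$(b)$ Every equation of its envelope has such a solution.

$(c)$ The trivial solution of (\ref{E}) is unstable.
\end{theorem}

\begin{remark}
The spectral condition in $(i)$ is automatic for $\chi=1$, and it is necessary for $\chi=-1$. Indeed, let $\chi=-1$ and let $u\ne0$ vanish at infinity. For the standard cut-off functions $\zeta$ of long intervals,
$$
(L\zeta u,\zeta u)=\int(\zeta')^2u^2\,dx-\int g(x,u)\zeta^2u^2\,dx<0.
$$
Thus Theorem~\ref{t1} decides the existence question for every linear part.
\end{remark}

Our second result gives a linear condition for existence, together with decay estimates. We say that $V$ is \emph{polynomially recurrent} if there are $C,s>0$ such that, for each $\delta\in(0,1)$, every interval of length $C\delta^{-s}$ contains a point $y$ with $\|T_yV-V\|_{BS}\le\delta$.

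A vector $\nu\in\R^d$ is \emph{Diophantine} if $|k\cdot\nu|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. The corresponding linear flow on $\T^d=\R^d/\Z^d$ becomes $\delta$-dense in time polynomial in $1/\delta$ \cite{bgw}. Hence $\mathcal V(\vartheta+\nu x)$ is polynomially recurrent for every H\"older continuous $\mathcal V$ and every phase $\vartheta$. So is a finite sum of periodic step functions whose frequencies form a Diophantine vector.

\begin{theorem}\label{t2}
Let equation (\ref{E}) be almost periodic, and let $\gamma>0$.

$(a)$ There is a nonzero solution that vanishes at infinity.

$(b)$ If $V$ is polynomially recurrent, there is a nonzero solution with $|z(x)|=O(|x|^{-n})$ for every $n$. In particular, $u\in H^1(\R)$.

$(c)$ Let $V(x)=\mathcal V(\vartheta+\nu x)$, where $\mathcal V$ is real analytic on $\T^2$, $\nu$ is Diophantine and $\vartheta$ is arbitrary. Then there is a nonzero solution with $|z(x)|\le Ce^{-c|x|}$ for some $c>0$.

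If instead $\gamma=0$, then no nonzero solution decays exponentially.
\end{theorem}

Thus, for the potentials in $(c)$, an exponentially localized soliton exists if and only if $\gamma>0$. In a spectral gap $\gamma>0$, and every solution that vanishes at infinity decays exponentially. So, for our nonlinearities, part $(a)$ contains the theorem of \cite{pa}.

\section{Variational Formulation}\label{s4}

From now on, all intervals $[a,b]$ have length at least $1$. A \emph{control} is a function $W\in L^1(a,b)$. For a nonzero solution of
\begin{equation}\label{lin}
-v''+Vv=\chi Wv
\end{equation}
write $v=r\sin\theta$ and $\chi v'=r\cos\theta$, with $r>0$. Then
\begin{equation}\label{pruf}
\theta'=\chi(\cos^2\theta-V\sin^2\theta)+W\sin^2\theta.
\end{equation}
Let $\Theta^W(\alpha)=\Theta^W_{a,b}(\alpha)$ be the value at $b$ of the solution with $\theta(a)=\alpha$. This map commutes with the shift of $\alpha$ by $\pi$. The variational equation of (\ref{pruf}) gives
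\begin{equation}\label{der}
\frac{d}{d\alpha}\Theta^W(\alpha)=\frac{r(a)^2}{r(b)^2},\qquad
\frac{d}{ds}\Theta^{W+s\varphi}(\alpha)\Big|_{s=0}=\frac1{r(b)^2}\int_a^b\varphi v^2\,dx.
\end{equation}
In particular, $\Theta^W(\alpha)$ increases with $\alpha$ and with $W$.

The \emph{cost} of a control is
$$
J(W)=\int_a^b\Lambda(x,W(x))\,dx,\qquad
\Lambda(x,w)=\max_{u\ge0}\Big(\frac12|w|u^2-F(x,u)\Big).
$$
The function $\Lambda$ is even, convex and $C^1$ in $w$, and $\Lambda/|w|\to\infty$ uniformly in $x$. For $w\ge0$,
\begin{equation}\label{leg}
\Lambda_w(x,w)=u^2/2\quad\Longleftrightarrow\quad w=g(x,u).
\end{equation}
Hence $\Lambda(x,w)$ is comparable to $|w|^q$ for bounded $w$, and $\Lambda(x,g(x,u))$ is comparable to $|u|^p$ for bounded $u$.

For $P\ge0$, let $\cS_P$ be the set of continuous nondecreasing functions $S$ on $\R$ such that $S(\theta+\pi)=S(\theta)+P$. They satisfy
\begin{equation}\label{almost}
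|S(t)-S(s)-P(t-s)/\pi|\le P.
\end{equation}
For $S\in\cS_P$ we define the Lax--Oleinik operator
\begin{equation}\label{LO}
(\K_{a,b}S)(\alpha)=\sup_W\big[S(\Theta^W_{a,b}(\alpha))-J(W)\big].
\end{equation}

A number $I$ is a \emph{subgradient} of $S$ at $\alpha$ if $S(\alpha+t)\ge S(\alpha)+It+o(t)$. It is a \emph{supergradient} if the opposite inequality holds. If both exist at a point, they are equal to each other and to the derivative.

In the next lemma, constants depend only on $\|V\|_{BS}$, on the bounds in $(ii)$ and $(iii)$, and on an upper bound for $P$.

\begin{lemma}\label{lmax}
Let $S\in\cS_P$ and $P>0$.

$(a)$ The supremum in (\ref{LO}) is attained. Every optimal control has the form $W=g(x,u(x))$, where $u$ solves (\ref{E}) and
$$
(u,\chi u')=\sqrt{2I}\,(\sin\theta,\cos\theta),\qquad I=|z|^2/2.
$$
Here $\theta$ is the controlled angle, and $u\equiv0$ is allowed. We call $(\theta,u)$ a \emph{maximizer} for $S$ on $[a,b]$.

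$(b)$ Every maximizer satisfies $|z|\le CP^{1/p}$ and $0\le W\le CP^{1/q}$.

$(c)$ The number $I(a)$ is a subgradient of $\K_{a,b}S$ at $\theta(a)$, and $I(b)$ is a supergradient of $S$ at $\theta(b)$.

$(d)$ The function $\K_{a,b}S$ belongs to $\cS_P$ and has Lipschitz constant at most $CP^{2/p}$.
\end{lemma}

\pf $(a)$ By (\ref{pruf}) and (\ref{almost}), the first term in (\ref{LO}) grows at most linearly with $\int|W|$. Since $\Lambda$ is superlinear, a maximizing sequence is uniformly integrable, and a subsequence converges weakly in $L^1$. The angles converge uniformly by the Arzel\`a--Ascoli theorem, and $J$ is weakly lower semicontinuous. So an optimal control $W$ exists. It is nonnegative, because otherwise $\max(W,0)$ would be strictly better.

The control $W$ minimizes $J$ among the controls with the same end angles. Apply the Lagrange multiplier rule to bounded variations supported in $\{W\le M\}$, and let $M\to\infty$. By (\ref{der}), the constraint is nondegenerate, and $\Lambda_w(x,W)=\mu v^2$ for some $\mu\ge0$. Put $u=\sqrt{2\mu}\,v$. Then $W=g(x,u)$ by (\ref{leg}), so $u$ solves (\ref{E}). Note that $I=\mu r^2$.

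$(b)$ Replace $W$ by zero on a unit interval $D\subset[a,b]$. The angle at the right end of $D$ drops by at most $C+\int_DW$. The angle at $b$ drops by at most this amount plus $\pi$. By optimality,
$$
\int_D\Lambda(x,W)\,dx\le P\Big(C+\int_DW\,dx\Big).
$$
Superlinearity gives $\int_DW\le C$, and then $\int_D\Lambda\le CP$. By Section~\ref{s2}, $|u|\ge\frac12\max_D|u|$ on a subinterval of definite length. Since $g\to\infty$, the bound on $\int_DW$ shows that $|u|\le C$. Hence $\int_D|u|^p\le CP$, and we apply (\ref{elem}) and $(iii)$.

$(c)$ Let $t_0,t_1$ be small. By (\ref{der}) and the implicit function theorem, there is a constant $s$ such that the control $W+s$ joins $\theta(a)+t_0$ to $\theta(b)+t_1$. Moreover,
$$
s\int_a^b v^2\,dx=r(b)^2t_1-r(a)^2t_0+o(|t_0|+|t_1|).
$$
Therefore $J(W+s)=J(W)+I(b)t_1-I(a)t_0+o(|t_0|+|t_1|)$. The two assertions follow by taking $t_1=0$ and $t_0=0$, respectively.

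$(d)$ Monotonicity and the shift relation are clear. By $(b)$, only uniformly bounded controls matter, so $\K_{a,b}S$ is the supremum of an equicontinuous family. It is thus continuous. At every point it has a subgradient in $[0,CP^{2/p}]$, which gives the Lipschitz bound.
\eop

Since the cost is additive, $\K_{a,c}=\K_{a,b}\K_{b,c}$. A pair is a maximizer for $S$ on $[a,c]$ if and only if it is a maximizer for $\K_{b,c}S$ on $[a,b]$ and for $S$ on $[b,c]$. We call a family $S_x\in\cS_P$ \emph{consistent} if $S_a=\K_{a,b}S_b$ whenever $b\ge a+1$.

\begin{lemma}\label{lcont}
Suppose that a sequence of shifts of one equation converges locally to (\ref{E}). Denote their operators by $\K^n$, and let $P_n\to P>0$.

$(a)$ If $S^n\in\cS_{P_n}$ and $S^n\to S$ locally uniformly, then $\K^n_{a,b}S^n\to\K_{a,b}S$ locally uniformly. Every sequence of maximizers with bounded end angles has a subsequence along which $(\theta,u,u')$ converges uniformly to a maximizer for $S$.

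$(b)$ Let $S^n_x\in\cS_{P_n}$ be consistent families, defined on intervals that exhaust $\R$ and normalized by $S^n_0(0)=0$. Then a subsequence converges, for every $x$, to a consistent family for (\ref{E}).
\end{lemma}

\pf $(a)$ By Lemma~\ref{lmax}$(b)$, we may restrict all controls to a fixed range $[0,M]$. On this set, the end angles and the costs converge uniformly. This proves the first assertion. The solutions $u_n$ are bounded in $C^1$, so by Gronwall's inequality a subsequence converges in $C^1$. By $(iii)$, the controls $g_n(x,u_n)$ then converge in $L^1$ to $g(x,u)$. Hence the limit is optimal.

$(b)$ Lemma~\ref{lmax} gives a common Lipschitz bound, and also $|\K^n_{a,b}S-S|\le C(b-a)$ for $S\in\cS_{P_n}$. Take a subsequence that converges for all integers $x$, and apply $(a)$.
\eop

\section{Invariant Foliations}\label{s5}

Let $S_x\in\cS_P$, $x\in\R$, be a consistent family with $P>0$. A \emph{leaf} is a pair $(\theta,u)$ on $\R$ that is a maximizer for $S_b$ on every interval $[a,b]$.

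\begin{definition}
The family is a \emph{foliation of area $P$} if for every $\alpha$ there is a leaf with $\theta(0)=\alpha$. A foliation is \emph{pinched} if $u\equiv0$ on some leaf.
\end{definition}

By Lemma~\ref{lmax}$(c)$, along every leaf
\begin{equation}\label{graph}
I(x)=S_x'(\theta(x)).
\end{equation}
The values of $\theta$ and $I$ at one point determine the leaf. Hence the graphs of the angles of different leaves are disjoint. Limits of leaves are leaves by Lemma~\ref{lcont}, so the leaf with $\theta(0)=\alpha$ depends continuously on $\alpha$. Replacing $\alpha$ by $\alpha+\pi$ replaces $(\theta,u)$ by $(\theta+\pi,-u)$. It follows that the graphs fill the $(x,\theta)$-plane, and that $S'_x(\theta)$ is continuous in both variables.

In particular, a shift of a foliation is a foliation of the shifted equation. In the situation of Lemma~\ref{lcont}$(b)$, a limit of foliations is a foliation, and a limit of pinched foliations is pinched.

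\begin{lemma}\label{lpinch}
If there is a pinched foliation, then (\ref{E}) has a nonzero solution that vanishes at infinity.
\end{lemma}

\pf Let $(\theta_0,0)$ be a leaf. Its cost is zero, so $S_x(\theta_0(x))$ is constant. Since $P>0$, (\ref{graph}) provides a leaf $(\theta,u)$ with $u\not\equiv0$ and $\theta_0<\theta<\theta_0+\pi$. Its cost on $[a,b]$ equals $S_b(\theta(b))-S_a(\theta(a))$, which is at most $P$. Since $u$ is bounded, this gives $u\in L^p(\R)$. Now apply (\ref{elem}).
\eop

\begin{lemma}\label{lstab}
Let (\ref{E}) be almost periodic, with foliations of arbitrarily small area. Then either there is a pinched foliation, or the trivial solution is stable.
\end{lemma}

\pf Suppose that one of the foliations satisfies $S'_{x_k}(\alpha_k)\to0$ for some $x_k,\alpha_k$. Shift by $x_k$ and pass to a subsequence. We obtain a pinched foliation of an equation in the envelope. Shifting that one by $-x_k$ and passing to the limit, we obtain a pinched foliation of (\ref{E}).

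Otherwise $\inf S'_x(\theta)>0$ for each foliation. The closed curves $I=S'_x(\theta)$ then surround a fixed disc, and they lie in the disc $|z|\le CP^{1/p}$. They consist of values of global solutions, so no solution can cross them. Since $P$ can be arbitrarily small, the trivial solution is stable.
\eop

We now measure the cost of one additional half-turn of the angle. For a control on $[a,b]$, put $\Delta(W)=\Theta^W_{a,b}(0)-\Theta^0_{a,b}(0)$. Define
\begin{equation}\label{m}
m=\inf\Big\{\frac{\pi J(W)}{\Delta(W)-3\pi}\ :\ \Delta(W)>3\pi\Big\},
\end{equation}
where the infimum is over all intervals and all controls.

\begin{lemma}\label{lm}
Let (\ref{E}) be recurrent. Then $m<\infty$. If $m>0$, then $\sigma(\chi L)\cap(0,\delta)=\emptyset$ for some $\delta>0$.
\end{lemma}

\pf Let $E>0$ belong to $\sigma(\chi L)$. Choose $\phi$ in the domain of $L$ with $\|\phi\|_2=1$ and $\|(\chi L-E)\phi\|_2\le E/4$. Then $\|\phi'\|_2\le C$, where $C$ depends only on $\|V\|_{BS}$ and on an upper bound for $E$.

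Take smooth functions $\zeta_j$ with $\sum\zeta_j^2=1$, supported in intervals of length $\ell\ge1$, such that $\sum(|\zeta_j'|^2+|\zeta_j''|^2)\le C\ell^{-2}$. For $\ell=C'(1+1/E)$ with $C'$ large,
$$
\sum_j\|(\chi L-E)\zeta_j\phi\|_2^2\le E^2/8+C\ell^{-2}<E^2/4.
$$
So some $\psi=\zeta_j\phi$ satisfies $\|(\chi L-E)\psi\|_2<\frac E2\|\psi\|_2$.

The function $\psi$ is supported in an interval $[a,b]$ of length $\ell$, and it satisfies all separated boundary conditions there. Hence every such boundary value problem for $\chi L$ has an eigenvalue in $(E/2,3E/2)$. In other words, as a constant control $t$ runs through this interval, $\Theta^t_{a,b}(\alpha)$ takes every value modulo $\pi$. Therefore
$$
\Theta^{2E}_{a,b}(\alpha)>\Theta^0_{a,b}(\alpha)+\pi\quad\mbox{for all }\alpha.
$$
By recurrence, this holds on infinitely many disjoint shifts of $[a,b]$. Let $W=2E$ on $n$ of them and $W=0$ in between. Then $\Delta(W)\ge n\pi$. Letting $n\to\infty$, we get $m\le\ell\sup_x\Lambda(x,2E)<\infty$. For $E\le1$ this reads $m\le CE^{q-1}$, which proves the second assertion.
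\eop

\begin{lemma}\label{lsub}
If (\ref{E}) is recurrent and has a foliation of area $P\le m$, then it has a pinched foliation.
\end{lemma}

\pf Let $\theta_0$ solve (\ref{pruf}) with $W=0$ and $\theta_0(0)=0$. Put $s(x)=S_x(\theta_0(x))$. Using the zero control, we get $s(a)\ge s(b)$ for $b\ge a+1$. On the other hand, let $W$ be optimal on $[0,b]$ for the initial angle $0$. By (\ref{almost}), (\ref{m}) and $P\le m$,
$$
s(0)\le s(b)+P+\frac P\pi\Delta(W)-J(W)\le s(b)+4P.
$$
Take a returning sequence with $y_1\ge1$ and $y_{k+1}\ge y_k+2$. The nonnegative numbers $s(y_k)-s(y_k+1)$ have a finite sum, so they tend to zero.

Shift by $y_k$ and pass to a limit foliation of (\ref{E}). For this foliation, the zero control is optimal on $[0,1]$ for some initial angle $\alpha$. By Lemma~\ref{lmax}$(c)$, $S'_0(\alpha)=0$. Hence the foliation is pinched.
\eop

\section{Passages and Barriers}\label{s6}

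By Lemma~\ref{lmax}$(b)$, the number $P$ bounds the amplitude of maximizers. We shall let $P$ decrease to zero at both ends of the line, changing it only where maximizers do not feel the change.

\begin{definition}
Let $0<P'\le P''$. An interval $[a,b]$ with a marked point $c\in[a+1,b-1]$ is a \emph{passage from $P'$ to $P''$} if for every $S\in\cS_{P'}$ there is $\rho\in\cS_{P''-P'}$ with the following property. Every maximizer for $\K_{c,b}S+\rho$ on $[a,c]$ ends at an angle near which $\rho$ is constant.
\end{definition}

\begin{prop}\label{pglue}
For every $P_0>m$ there is $X$ with the following property. Let $P_0\ge P_1\ge\dots>0$. Suppose that (\ref{E}) has passages from $P_k$ to $P_{k-1}$, $k\ge1$, with marked points $c_k$. Suppose that they lie in $[X,\infty)$ in increasing order, at mutual distances at least $1$. Suppose the same for the reflected equation, with marked points $\tilde c_k$. Then (\ref{E}) has a nonzero solution on $\R$ such that
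\begin{equation}\label{bound}
|z(x)|\le CP_k^{1/p}\quad\mbox{if }x\ge c_k\mbox{ or }x\le-\tilde c_k.
\end{equation}
\end{prop}

\pf Since $P_0>m$, there is a control $W^*$ on an interval $[a,b]$ with
\begin{equation}\label{core}
J(W^*)<\frac{P_0}\pi(\Delta(W^*)-3\pi).
\end{equation}
Put $X=\max(|a|,|b|)+1$, and fix $n$.

Start with the function $P_n\theta/\pi$ at the right end of the $n$-th passage. Move to the left by means of the operators $\K$. At each point $c_k$, add the function $\rho_k$ supplied by the $k$-th passage. We arrive at $b$ with a function $S\in\cS_{P_0}$. The same procedure for the reflected equation gives a function $\tilde S\in\cS_{P_0}$ at the point $-a$. Let $\alpha\in[0,\pi)$ be a maximum point of the $\pi$-periodic function
\begin{equation}\label{match}
\alpha\mapsto\tilde S(-\alpha)+(\K_{a,b}S)(\alpha).
\end{equation}

Starting from the angle $\alpha$, follow maximizers for the functions just constructed, successively on $[a,c_1]$, $[c_1,c_2]$, \dots, $[c_{n-1},c_n]$. At each inner junction $c_k$, the function $\rho_k$ is locally constant. By Lemma~\ref{lmax}$(c)$, the incoming value of $I$ is then a supergradient, and the outgoing value a subgradient, of one and the same function. So these values agree, and we obtain a solution $u_n$ of (\ref{E}) on $[a,c_n]$.

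Likewise, starting from the angle $-\alpha$ at $-a$, we obtain a solution $\tilde u_n$ of the reflected equation. Let $I$ and $\tilde I$ be the initial values for these two solutions. Then $I-\tilde I$ is a subgradient of (\ref{match}) at a maximum point, so $I=\tilde I$. Consequently, $-\tilde u_n(-x)$ continues $u_n$ to a solution on $[-\tilde c_n,c_n]$. By Lemma~\ref{lmax}$(b)$, this solution is bounded by $CP_0^{1/p}$ and satisfies (\ref{bound}) on its domain.

Let $W=g(x,u_n)$ on $[a,b]$. Compare the optimal pair $(\alpha,W)$ with the pair $(0,W^*)$. Since $\tilde S(-\alpha)\le\tilde S(0)$ and $\Theta^W(\alpha)\le\Theta^W(0)+\pi$, we have
$$
S(\Theta^W(0))+P_0\ge S(\Theta^{W^*}(0))-J(W^*).
$$
By (\ref{almost}), this gives
$$
J(W^*)\ge\frac{P_0}\pi(\Delta(W^*)-\Delta(W))-2P_0.
$$
Together with (\ref{core}), it yields $\Delta(W)>\pi$.

A subsequence of $u_n$ converges in $C^1_{\rm loc}$ to a solution $u$ that satisfies (\ref{bound}). On $[a,b]$ we have $\Delta(g(\cdot,u))\ge\pi$, so $u\not\equiv0$.
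\eop

There are two sources of passages. The first is the absence of foliations.

\begin{lemma}\label{lsoft}
Let (\ref{E}) be recurrent and have no foliation of area $P>0$. Then $P$ has a neighborhood such that, for any $P'\le P''$ in it, there are passages from $P'$ to $P''$ arbitrarily far to the right.
\end{lemma}

\pf Suppose not. Then there are $P_n'\le P_n''$, both tending to $P$, and a returning sequence $c_n$, such that $[c_n-n,c_n+n]$ with the marked point $c_n$ is not a passage from $P_n'$ to $P_n''$. Shift this interval to $[-n,n]$. Let $S^n\in\cS_{P'_n}$ be a function for which no suitable $\rho$ exists. After normalization, a subsequence of the families $S^n_x=\K^n_{x,n}S^n$ converges to a consistent family $S_x\in\cS_P$, by Lemma~\ref{lcont}$(b)$.

Fix $\alpha$. Choose $\rho_n\in\cS_{P_n''-P_n'}$ with $\rho_n(0)=0$ that is locally constant outside $[\alpha,\alpha+1/n]+\pi\Z$. By the choice of $S^n$, some maximizer for $S^n_0+\rho_n$ on $[-n,0]$ ends in this set. After adding a multiple of $\pi$, it ends in $[\alpha,\alpha+1/n]$. Continue its angle by a maximizer for $S^n$ on $[0,n]$.

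Since $\rho_n\to0$ locally uniformly, Lemma~\ref{lcont}$(a)$ applies. It gives a limit with $\theta(0)=\alpha$ that is a maximizer for $S_0$ on $[-j,0]$ and for $S_j$ on $[0,j]$, for every $j$. This limit is a leaf. As $\alpha$ was arbitrary, $S_x$ is a foliation of area $P$, a contradiction.
\eop

The second source is linear hyperbolicity on a finite interval. Let $\gamma$ be a positive number, and put $\eps=\gamma/(24q)$.

\begin{definition}
An interval $B=[c-\ell,c+\ell]$ is a \emph{barrier} of size $\ell$ if
\begin{equation}\label{bar}
\|A(y,x)\|\le e^{\gamma|y-x|+\eps\ell}\quad(x,y\in B),\qquad
\|A(c+\ell,c-\ell)\|\ge e^{(2\gamma-\eps)\ell}.
\end{equation}
\end{definition}

\begin{lemma}\label{lbar}
For every barrier of sufficiently large size $\ell$, there are $\beta<\beta'<\beta+\pi$ with the following property. If $\int_B|W|\le e^{-5\eps\ell}$, then every nonzero solution of (\ref{lin}) satisfies
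\begin{align*}
r(c-\ell)&\ge e^{\gamma\ell/2}r(c)\quad\mbox{if }\theta(c)\in[\beta,\beta'],\\
r(c+\ell)&\ge e^{\gamma\ell/2}r(c)\quad\mbox{if }\theta(c)\in[\beta',\beta+\pi].
\end{align*}
\end{lemma}

\pf Put $A_\pm=A(c\pm\ell,c)$, and let $e,e^\perp$ be an orthonormal basis. In $SL_2(\R)$, the inverse of a matrix is conjugate to its transpose by the rotation through a right angle. Hence
$$
\|A_+A_-^{-1}\|\le|A_+e|\,|A_-e^\perp|+|A_+e^\perp|\,|A_-e|.
$$
By (\ref{bar}), it follows that $\max(|A_+e|,|A_-e|)\ge\frac12e^{(\gamma-2\eps)\ell}$ for every unit vector $e$.

Each of $A_\pm$ maps some unit vector into the unit disc. So the quadratic form $|A_-e|^2-|A_+e|^2$ takes both signs. Let $[\beta,\beta']$ be the interval of angles, modulo $\pi$, on which it is nonnegative.

By (\ref{bar}), Duhamel's formula and Gronwall's inequality, the control $W$ changes $A_\pm$ by at most
$$
2e^{(\gamma+2\eps)\ell}\int_B|W|\,dx\le2e^{(\gamma-3\eps)\ell}.
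$$
It remains to note that $\frac12e^{(\gamma-2\eps)\ell}-2e^{(\gamma-3\eps)\ell}\ge e^{\gamma\ell/2}$ for large $\ell$.
\eop

\begin{lemma}\label{lhard}
If $[c-\ell,c+\ell]$ is a barrier and $\ell$ is sufficiently large, then $[c-\ell,c+\ell+1]$, with the marked point $c$, is a passage from $P'=e^{-\gamma\ell/2}$ to $P''=e^{-\gamma\ell/4}$.
\end{lemma}

\pf By Lemma~\ref{lmax}, all optimal controls below are bounded by $C(P'')^{1/q}=Ce^{-6\eps\ell}$. So Lemma~\ref{lbar} applies to them. Also, all functions produced by $\K$ below have Lipschitz constant at most $1$.

Given $S\in\cS_{P'}$, put $S_+=\K_{c+\ell,c+\ell+1}S$ and $S_c=\K_{c,c+\ell}S_+$. Take an optimal control on $[c,c+\ell]$ for the initial angle $\beta+\pi$, and use it for the initial angle $\beta'$. By (\ref{der}) and Lemma~\ref{lbar}, the two end angles differ by at most $\pi e^{-\gamma\ell}$. Hence $S_c(\beta+\pi)-S_c(\beta')\le\pi e^{-\gamma\ell}$, and
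$$
S_c(\beta')-S_c(\beta)\ge P'-\pi e^{-\gamma\ell}>P'/2.
$$
Choose $\beta_1\in(\beta,\beta')$ with $S_c(\beta')-S_c(\beta_1)>P'/2$. Let $\rho\in\cS_{P''-P'}$ be locally constant outside $[\beta,\beta_1]+\pi\Z$.

Suppose that a maximizer for $S_c+\rho$ on $[c-\ell,c]$ starts at $\alpha$ and ends in $[\beta,\beta_1]$. By (\ref{der}) and Lemma~\ref{lbar}, the same control leads to $\beta'$ from some $\alpha'\in[\alpha,\alpha+\pi e^{-\gamma\ell}]$. So the function $\K_{c-\ell,c}(S_c+\rho)$ grows by more than $P'/2$ between $\alpha$ and $\alpha'$. This contradicts its Lipschitz bound, and therefore $\rho$ has the required property.
\eop

\section{Proof of Main Results}\label{s7}

Let $\tilde m$ be the number (\ref{m}) for the reflected equation. All our assertions are invariant under reflection, so we assume that $m\le\tilde m$.

\begin{prop}\label{pex}
Let (\ref{E}) be recurrent. Then it has a nonzero solution that vanishes at infinity, except possibly when $m=0$ and (\ref{E}) or its reflection has foliations of arbitrarily small area.
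\end{prop}

\pf Suppose that $m>0$. If one of the two equations has a foliation of area at most $m$, the solution is given by Lemmas~\ref{lsub} and~\ref{lpinch}. So, whether $m>0$ or $m=0$, we may assume that there is $P_*>0$, with $P_*\ge m$, such that neither equation has a foliation with area in $(0,P_*]$.

Every $P\in(0,P_*]$ has a neighborhood as in Lemma~\ref{lsoft}, for both equations. By compactness, there is a sequence $P_k\downarrow0$ with $P_0>P_*$ such that any two consecutive terms lie in one of these neighborhoods. Choose the corresponding passages one after another, and apply Proposition~\ref{pglue}.
\eop

{\em Proof of Theorem~\ref{t1}\/}. A nonzero solution that vanishes at infinity is arbitrarily small at some points. So $(a)$ implies $(c)$.

Assume $(c)$, which then holds for the reflected equation too. In the exceptional case of Proposition~\ref{pex}, Lemma~\ref{lstab} gives a pinched foliation of one of the two equations, and Lemma~\ref{lpinch} applies. Hence $(c)$ implies $(a)$.

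By continuous dependence, stability passes to limits of shifts. So all equations of the envelope are stable or unstable together, and $(a)$ is equivalent to $(b)$.
\eop

A \emph{chain} is a sequence of barriers $B_k$ of sizes $2^k$, $k\ge k_0$, which lie in increasing order at mutual distances at least $2$.

\begin{prop}\label{pdec}
Let (\ref{E}) be recurrent and $\gamma>0$. Suppose that, for some fixed $k_0$, both (\ref{E}) and its reflection have families of chains with members lying arbitrarily far to the right. Then there are a nonzero solution, and chains $B_k$ and $\tilde B_k$ from these families, such that for all large $k$
\begin{equation}\label{dec}
|z(x)|^p\le C\exp(-\gamma2^{k-1})
\end{equation}
whenever $x$ lies to the right of $B_k$, or $-x$ lies to the right of $\tilde B_k$.
\end{prop}

\pf Discarding the first barriers, we may assume that $k_0$ is as large as needed.

\vspace{1ex}

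{\bf Case 1}: $m=0$. Put $P_j=\exp(-\gamma2^{k_0+j}/4)$. By Lemma~\ref{lhard}, the barrier with index $k_0+j-1$ gives a passage from $P_j$ to $P_{j-1}$. Since $P_0>m$, Proposition~\ref{pglue} applies to any two chains that lie far enough to the right. It gives (\ref{dec}).

\vspace{1ex}

{\bf Case 2}: $m>0$. Let $u$ be the solution given by Proposition~\ref{pex}, and let $W=g(x,u)$. By symmetry, it is enough to treat $x\to+\infty$. We first show that, for all large $x$,
\begin{equation}\label{tail}
\sup_{y\ge x+1}|z(y)|^p\le C|z(x)|^2.
\end{equation}
By Lemma~\ref{lm}, $\sigma(\chi L)$ misses an interval $(0,\delta)$. The spectral theorem then gives $\|L\phi\|_2^2\ge\delta(\chi L\phi,\phi)$ on the domain of $L$.

Let $x$ be so large that $W\le\delta/4$ on $[x,\infty)$. Take $\phi=\zeta u$, where $\zeta$ is a standard cut-off function, equal to $1$ on $[x+1,y]$ and supported in $[x,y+1]$. Then $\chi L\phi=W\phi+h$, where
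$$
\|h\|_2^2+|(h,\phi)|\le R:=C(|z(x)|^2+|z(y)|^2).
$$
Consequently,
$$
\delta\int W\phi^2\,dx-\delta R\le2\int W^2\phi^2\,dx+2R\le\frac\delta2\int W\phi^2\,dx+2R.
$$
Letting $y\to\infty$, we get $\int_{x+1}^\infty|u|^p\le C|z(x)|^2$. Together with (\ref{elem}), this proves (\ref{tail}).

Now choose a chain so far to the right that (\ref{tail}) holds on it, and $|z|^p\le\exp(-\gamma2^{k_0}/4)$ on $B_{k_0}$. Suppose that $|z|^p\le e^{-\gamma\ell/4}$ on $B_k=[c-\ell,c+\ell]$, where $\ell=2^k$. Then $W\le Ce^{-6\eps\ell}$ on $B_k$, and Lemma~\ref{lbar} gives $|z(c)|\le e^{-\gamma\ell/2}$. By (\ref{tail}),
$$
|z|^p\le Ce^{-\gamma\ell}\le e^{-\gamma\ell/2}\quad\mbox{on }[c+1,\infty).
$$
This is (\ref{dec}) for $k$, and it is also the inductive hypothesis for $k+1$.
\eop

{\em Proof of Theorem~\ref{t2}\/}. Let $\gamma>0$ be the Lyapunov exponent. By (\ref{upper}), the first condition in (\ref{bar}) holds on every sufficiently long interval. By (\ref{gam}), for each $\ell$ there is $c$ with $\|A(c+\ell,c-\ell)\|\ge\frac12e^{2\gamma\ell}$. For any $\kappa>0$, Duhamel's formula and (\ref{upper}) give
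$$
\|A(c+y+\ell,c+y-\ell)-A(c+\ell,c-\ell)\|\le C_\kappa^2(2\ell+1)e^{2(\gamma+\kappa)\ell}\|T_yV-V\|_{BS}.
$$
So, for large $\ell$, the point $c+y$ is the center of a barrier of size $\ell$ whenever $\|T_yV-V\|_{BS}\le e^{-3\kappa\ell}$.

$(a)$ Such points $y$ are relatively dense. Hence, for each large $\ell$, there is $\psi(\ell)$ such that every interval of length $\psi(\ell)$ contains a barrier of size $\ell$. The same holds for the reflected equation. Thus, for every $X$, there is a chain with
$$
B_k\subset\Big[X,\ X+\sum_{j=k_0}^k(\psi(2^j)+2)\Big].
$$
Proposition~\ref{pdec} gives the solution.

$(b)$ If $V$ is polynomially recurrent, we can take $\psi(\ell)\le C_\kappa e^{3s\kappa\ell}$ for every $\kappa>0$. Then (\ref{dec}) gives decay faster than any power.

$(c)$ By (\ref{dec}), it suffices to show that we can take $\psi(\ell)=C\ell$. We use Lagrange interpolation, as in \cite{ji}. We may assume that $\nu_1>0$. Put $\xi=\nu_2/\nu_1$, fix $x_0$, and let $x_j=x_0+j/\nu_1$. Then
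$$
A(x_j+\ell,x_j-\ell)=M(j\xi),
$$
where the matrix function $M(t)$ is $1$-periodic, holomorphic in a fixed strip, and bounded there by $e^{C\ell}$. All constants are independent of $x_0$. By (\ref{gam}), $\max_\R\|M\|\ge C^{-1}e^{2\gamma\ell}$. A partial sum $N$ of the Fourier series of $M$, of degree $n=\lceil C\ell\rceil$, differs from $M$ by at most $1$ on $\R$.

Consider the function $\log|1-e^{2\pi it}|$, truncated from below at the level $-C\log k$. It has mean $o(1)$ and variation $O(\log k)$. Since $\xi$ is Diophantine, the discrepancy of $k$ consecutive points $t+j\xi$ is bounded by a negative power of $k$, uniformly in $t$. By Koksma's inequality \cite{kn}, the sum of the truncated function over these points is $o(k)$. For large $C$, the truncation does not affect the points $\xi,\dots,k\xi$. With $\zeta_j=e^{2\pi ij\xi}$, we conclude that, uniformly in $0\le j\le2n$ and $|\zeta|=1$,
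$$
\prod_{0\le l\le2n,\ l\ne j}\frac{|\zeta-\zeta_l|}{|\zeta_j-\zeta_l|}\le e^{o(n)}.
$$
Lagrange's formula now gives
$$
\max_\R\|N\|\le e^{o(n)}\max_{0\le j\le2n}\|N(j\xi)\|.
$$
So one of the points $x_0,\dots,x_{2n}$ is the center of a barrier, as required.

\vspace{1ex}

Finally, let $\gamma=0$, and let $u\not\equiv0$ decay exponentially. The function $w=A(x,0)^{-1}z$ satisfies $|w'|\le\|A(x,0)\|^2g(x,u)|w|$. By (\ref{upper}) and $(iii)$, the coefficient is integrable, so $|w|$ is bounded away from zero. Then $|z(x)|\ge c/\|A(x,0)\|$, which contradicts exponential decay.
\eop

\section{Applications}\label{s8}

In the model of a layered Kerr medium used in \cite{pa} (see also \cite{pam}), the profile of a wave of frequency $\omega\ne0$ satisfies
\begin{equation}\label{opt}
-u''-\omega^2\epsilon(x)u=\chi Q(x)u^3.
\end{equation}
The functions $\epsilon$ and $Q$ are Stepanov almost periodic and lie between positive constants. Assumptions $(i)$--$(iii)$ hold for both signs of $\chi$. By Theorem~\ref{t2}, a decaying profile exists at every frequency with positive Lyapunov exponent, inside the spectrum as well as in the gaps. It has finite energy if, for instance, $\epsilon$ is a sum of two periodic step functions with a Diophantine ratio of periods.

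Instability can be checked on finite intervals. This makes Theorem~\ref{t1} effective even when $\gamma=0$. The next result includes (\ref{opt}).

\begin{theorem}\label{t3}
Let $V_0,V_1$ be Stepanov almost periodic, and let $\nu\in\R^d$, $d\ge2$, have rationally independent components. There is a dense $G_\delta$ subset of the positive functions in $C(\T^d)$ such that, for $Q$ in this subset, the equation
$$
-u''+(V_0-\lambda V_1)u=\chi Q(\nu x)u^3
$$
has a nonzero solution vanishing at infinity for every real $\lambda$ for which $(i)$ holds.
\end{theorem}

\pf Let $\mathcal O_n$ be the set of $Q$ such that, for every $|\lambda|\le n$, some solution goes from $|z|<1/n$ to $|z|>1$ on a finite interval. This set is open, by continuous dependence and the compactness of $[-n,n]$. By Theorem~\ref{t1}, it suffices to prove that it is dense.

Fix $Q$, $\lambda$ and $0<\kappa<\min Q$. We claim that such a solution exists on some interval $[0,x_1]$ after $Q(\nu x)$ is replaced by $Q(\nu x)+\eta(x)$, with a suitable measurable $|\eta|\le\kappa$.

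Suppose not. Let $U_j$ be the set of values $z(j)$ that can be reached from $|z(0)|<1/n$ with such functions $\eta$. It is an open subset of the unit disc. Its image $U_j'$ under the unperturbed flow from $j$ to $j+1$ has the same area and lies in $U_{j+1}$. In particular, these areas are at least $\pi/n^2$.

Let $z_*\in U_j'$ with $|z_*|\ge1/(2n)$, and let $u$ be the unperturbed solution on $[j,j+1]$ that ends at $z_*$. The derivative of the end point with respect to $\eta$ has the form $\eta\mapsto\int_j^{j+1}\eta\,k\,dx$, with $k(x)\in\R^2$. For a unit vector $e$ we have $e\cdot k=u^3w$, where $w$ solves the linearized equation and has Cauchy data of length $1$ at $j+1$. The zeros of $u$ and $w$ are isolated, and the shifts of the coefficients are precompact. Hence $\int(e\cdot k)^2dx\ge c>0$, uniformly in $j$, $z_*$ and $e$.

Apply the inverse function theorem to the family $\eta=t\cdot k$, $t\in\R^2$. It shows that $U_{j+1}$ contains the disc of radius $\varrho$ about $z_*$, with $\varrho>0$ independent of $j$ and $z_*$. Taking $z_*$ of nearly maximal length in $U_j'$, we see that the area of $U_j$ grows by at least $\varrho^2$ at each step. This is impossible, and the claim is proved.

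The property in the claim persists under small changes of $\lambda$, and of the coefficients in $L^1(0,x_1)$. So we may take $\eta$ continuous, and finitely many pairs $(\eta,x_1)$ serve all $|\lambda|\le n$. Move their intervals by common almost periods of $V_0$, $V_1$ and $Q(\nu\,\cdot)$ so that they become disjoint. The map $x\mapsto\nu x$ embeds their union in $\T^d$. By Tietze's theorem, the functions $\eta$ have a common continuous extension to $\T^d$, bounded by $\kappa$. Adding it to $Q$, we get an element of $\mathcal O_n$.
\eop

\begin{remark}
Theorem~\ref{t3} applies to $V_0=0$, $V_1=1$ and $\lambda>0$, that is, inside a purely absolutely continuous spectrum. These solutions do not have finite energy. Indeed, if $u^2$ were integrable, Gronwall's inequality would keep $|z|$ away from zero. So ``vanishes at infinity'' cannot be replaced by ``has finite energy'' in Theorem~\ref{t1}.
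\end{remark}

Proposition~\ref{pdec} requires only recurrence, so it applies to random media. Let
$$
V(x)=\sum_{j\in\Z}\eta_jw(x-j),
$$
where $w\in L^\infty$ is nonzero and supported in $[0,1]$, and the $\eta_j$ are bounded, nonconstant, independent and identically distributed. Let $A_\lambda$ be the transfer matrix of $V-\lambda$, and let $\gamma(\lambda)$ be its almost sure Lyapunov exponent.

By \cite{bu}, there is a discrete set $Z\subset\R$ with the following property. On each compact interval $\Sigma\subset\R\setminus Z$, the function $\gamma$ is positive and continuous, and for every $\kappa>0$ there are $C,c>0$ such that
\begin{equation}\label{ldt}
\mathbb P\Big(\Big|\frac1n\log\|A_\lambda(n,0)\|-\gamma(\lambda)\Big|>\kappa\Big)\le Ce^{-cn},\qquad\lambda\in\Sigma,\ n\ge1.
\end{equation}

\begin{theorem}\label{t4}
Let $p>2$. With probability one, the equation
$$
-u''+(V-\lambda)u=|u|^{p-2}u
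$$
has a nonzero exponentially decaying solution simultaneously for all $\lambda\in\R\setminus Z$.
\end{theorem}

\pf By Poincar\'e's recurrence theorem, almost surely the equation is recurrent for all $\lambda$. It is enough to treat one interval $\Sigma$.

Fix $\lambda\in\Sigma$ and an interval of length $2\ell$ with integer ends. Consider (\ref{bar}) with $\gamma=\gamma(\lambda)$ and with $\eps/2$ in place of $\eps$. It fails with probability at most $Ce^{-c\ell}$. To see this, apply (\ref{ldt}) to all pairs of integers whose distance exceeds a small multiple of $\ell$, and use the trivial exponential bound for the other pairs. If it holds and $\ell$ is large, then the interval is a barrier for all $\lambda'\in\Sigma$ with $|\lambda'-\lambda|\le e^{-C_1\ell}$, by Duhamel's formula and the continuity of $\gamma$.

Choose an integer $M>C_1/c$, and place $M$ disjoint intervals of this kind in $[4M\ell,8M\ell-2]$. Use their independence, and an $e^{-C_1\ell}$-net in $\Sigma$. Outside an event of probability $Ce^{(C_1-cM)\ell}$, for every $\lambda\in\Sigma$ one of them is a barrier. These probabilities are summable over $\ell=2^k$.

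Hence, for some $k_0$, the following event has positive probability: for every $\lambda\in\Sigma$ there is a chain with $B_k\subset[0,8M2^k]$ for all $k\ge k_0$. By ergodicity, almost surely this event occurs for arbitrarily large integer shifts of $V$. The same is true for the reflected equation. Proposition~\ref{pdec} now gives a solution, and (\ref{dec}) shows that it decays exponentially.
\eop

\begin{thebibliography}{99}

\bibitem{af} C. Albanese, J. Fr\"ohlich, Perturbation theory for periodic orbits in a class of infinite dimensional Hamiltonian systems, Comm. Math. Phys. 138 (1991), 193--205.

\bibitem{afs} C. Albanese, J. Fr\"ohlich, T. Spencer, Periodic solutions of some infinite-dimensional Hamiltonian systems associated with non-linear partial difference equations II, Comm. Math. Phys. 119 (1988), 677--699.

\bibitem{bd} T. Bartsch, Y. Ding, On a nonlinear Schr\"odinger equation with periodic potential, Math. Ann. 313 (1999), 15--37.

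\bibitem{be} P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, J. Amer. Math. Soc. 21 (2008), 615--669.

\bibitem{bgw} J. Bourgain, F. Golse, B. Wennberg, On the distribution of free path lengths for the periodic Lorentz gas, Comm. Math. Phys. 190 (1998), 491--508.

\bibitem{bu} V. Bucaj, D. Damanik, J. Fillman, V. Gerbuz, T. VandenBoom, F. Wang, Z. Zhang, Positive Lyapunov exponents and a large deviation theorem for continuum Anderson models, briefly, J. Funct. Anal. 277 (2019), 3179--3186.

\bibitem{cmn} V. Coti Zelati, P. Montecchiari, M. Nolasco, Multibump homoclinic solutions for a class of second order, almost periodic Hamiltonian systems, NoDEA 4 (1997), 77--99.

\bibitem{fsw} J. Fr\"ohlich, T. Spencer, P. Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 132 (1990), 5--25.

\bibitem{fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 797--815.

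\bibitem{ji} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999), 1159--1175.

\bibitem{ka} G. Kopidakis, S. Aubry, Intraband discrete breathers in disordered nonlinear systems II: Localization, Physica D 139 (2000), 247--275.

\bibitem{kn} L. Kuipers, H. Niederreiter, Uniform Distribution of Sequences, Wiley, 1974.

\bibitem{lz} B. M. Levitan, V. V. Zhikov, Almost Periodic Functions and Differential Equations, Cambridge University Press, 1982.

\bibitem{lw} W. Liu, W.-M. Wang, Nonlinear Anderson localized states at arbitrary disorder, arXiv:2201.00173.

\bibitem{ma} J. N. Mather, Variational construction of orbits of twist diffeomorphisms, J. Amer. Math. Soc. 4 (1991), 207--263.

\bibitem{or} R. Ortega, The stability of the equilibrium of a nonlinear Hill's equation, SIAM J. Math. Anal. 25 (1994), 1393--1401.

\bibitem{pam} A. Pankov, Periodic nonlinear Schr\"odinger equation with application to photonic crystals, Milan J. Math. 73 (2005), 259--287.

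\bibitem{pa} A. Pankov, Gap solitons in almost periodic one-dimensional structures, arXiv:1410.3287.

\bibitem{stt} E. Serra, M. Tarallo, S. Terracini, On the existence of homoclinic solutions for almost periodic second order systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 783--812.

\bibitem{ss} E. Sorets, T. Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials, Comm. Math. Phys. 142 (1991), 543--566.

\end{thebibliography}

\end{document}
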